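\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sph}{\mathcal{S}}

\begin{document}

\title[Compact shrinking GRS with large volume]
{On compact shrinking gradient Ricci solitons which have arbitrarily large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Bishop's volume bound has no analogue for shrinking gradient Ricci
solitons: in each dimension $n\geq 6$, a fixed closed manifold carries normalized
shrinking solitons of arbitrarily large volume.
\end{abstract}

\maketitle

\section{Introduction}

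By the theorems of Myers and Bishop, the diameter and the volume of a compact
Einstein manifold with $\Rc=\frac12 g$ are at most those of the round sphere.
For compact shrinking gradient Ricci solitons (GRS), upper bounds have been
obtained by Weber (\cite{Weber}) in terms of the scalar curvature, by Munteanu and
Wang (\cite{MW}) in terms of the injectivity radius, and by Wu (\cite{JYWu}) in
terms of the entropy and an integral of the scalar curvature. In the K\"ahler case
no such quantity is needed. Guo, Phong, Song and Sturm (\cite{GPSS}) bounded the
diameter and the scalar curvature by dimensional constants, and Li and Zhang
(\cite{LZ}) recently extended the scalar curvature bound to the noncompact case.

One may ask whether the volume of every normalized compact shrinking GRS is
bounded by a constant $C(n)$. Munteanu and Wang (\cite{MW}) bound the volume in terms
of the injectivity radius, and leave open whether there is a universal
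bound for the diameter. By the growth estimates for the potential and for the volume
(\cite{CaoZhou}, \cite{HM}), a universal bound for either the diameter or the scalar
curvature would imply one for the volume. So the volume bound is the weakest of the
three assertions, and a soliton may well be long without being large (see the
example in \S\ref{sec main}). The volume bound holds in dimensions at most $3$ and
for K\"ahler solitons. To our knowledge it has been open otherwise.

\medskip
In this paper we show that it fails in every dimension $n\geq6$, even if the
manifold is fixed. For $6\leq n\leq 9$ and all large even $k$, we construct a
shrinking GRS on $\Sph^2\times\Sph^{n-2}$ whose volume is at least a constant times
$k^{(n-2)/2}$ (Theorem \ref{thm main} below). Products with spheres give the
remaining dimensions.

One step of the construction parallels the splitting at infinity of Chow and Lu
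(\cite{ChowLu}). They showed that, far out on a shrinking GRS with controlled
curvature, the function $2\sqrt f$ has almost unit gradient and almost zero
Hessian. At a maximum point of $f$ this must break down. We look for a
soliton made of a core, a long region which almost splits, and a cap modelled on
Hamilton's cigar (\cite{Hamilton}). We show in \S\ref{sec split} that the
splitting is stable in the inward direction. As a result, a distant cap is almost
indistinguishable, as seen from the core, from a complete conical end.

The cores are perturbations of the asymptotically conical solitons of Angenent and
Knopf (\cite{AK}). The oscillation which produces them goes back to B\"ohm
(\cite{Bohm}) and, for solitons, to Dancer, Hall and Wang (\cite{DHW}). Since we need
existence in a form which survives perturbation, we give a full proof in
\S\ref{sec core}. The cap is suggested by the K\"ahler orbifold solitons of Feldman,
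Ilmanen and Knopf (\cite{FIK}). Maximum principles like those in Lemma
\ref{lem signs} have been used by Kotschwar (\cite{Kotschwar}) and Appleton
(\cite{Appleton}).

\medskip
We end this section with the equations which we shall use. A shrinking GRS
$(\mathcal{M}^n,g,f)$ is \textbf{normalized} if
\begin{equation}\label{eq GRS}
\Rc+\nabla^2f=\tfrac12 g\quad\text{and}\quad R+|\nabla f|^2=f .
\end{equation}
If it is complete, then $R\geq0$ by Chen (\cite{Chen}), so that $2\sqrt f$ is
$1$-Lipschitz.

Fix $p\in\{2,3,4,5\}$, and let $m\doteqdot p+3$ and $n\doteqdot m+1$. Write the unit
round metric on $\Sph^3$ as $g_H+\vartheta^2$, where $\vartheta$ is the $1$-form dual
to the unit Hopf vector field. Let $\mathbb{Z}_k$ be the subgroup of order $k$ of the
Hopf circle. On the product of an interval with
$\Sph^p\times(\Sph^3/\mathbb{Z}_k)$ we consider
\begin{equation}\label{eq metric}
g=dt^2+c(t)^2g_{\Sph^p}+a(t)^2g_H+b(t)^2\vartheta^2,\qquad f=f(t).
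\end{equation}
Define $x=(x_1,x_2,x_3)$ by
\[
c=\sqrt{\tfrac{p-1}{m-1}}\,e^{x_1},\qquad a=\beta_0e^{x_2},\qquad b=\beta_0e^{x_3},
\qquad\text{where }\beta_0\doteqdot\sqrt{\tfrac{2}{m-1}} .
\]
The Ricci eigenvalues of a level set of $t$ are
\[
r_1=\frac{p-1}{c^2},\qquad r_2=\frac4{a^2}-\frac{2b^2}{a^4},\qquad r_3=\frac{2b^2}{a^4},
\]
with multiplicities $(d_1,d_2,d_3)=(p,2,1)$. For $V\in\mathbb{R}^3$ we write
$\tr V=\sum d_iV_i$, $|V|^2=\sum d_iV_i^2$ and $|V|_\infty=\max|V_i|$. Let
$\one=(1,1,1)$, $S\doteqdot\tr r$, $L\doteqdot x'$ and $\xi\doteqdot\tr L-f'$. Then
$\Rc+\nabla^2f=\lambda g$ is equivalent to (see \cite{DHW})
\begin{equation}\label{eq ODE}
x'=L,\qquad L'=-\xi L+r-\lambda\one,\qquad \xi'=-|L|^2-\lambda .
\end{equation}
This system does not involve $k$, and it is invariant under
$(t,L,\xi)\mapsto(-t,-L,-\xi)$. Let $H\doteqdot\xi^2-|L|^2-S+2\lambda m$, and let
$W>0$ solve $W'=\xi W$. Using $S'=-2\sum d_ir_iL_i$, one computes
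\begin{equation}\label{eq H}
H'=2\lambda f',\qquad (Wf')'=W(n\lambda-H),\qquad R=H-(f')^2 .
\end{equation}
Unless stated otherwise, $\lambda=\frac12$ and $f=H$, so that \eqref{eq GRS} holds.
One solution is the \textbf{Ricci-flat cone}, given by $x=(\log t)\one$,
$\xi=\frac mt-\frac t2$ and $f=\frac{t^2}4$.

We also use the variables
\[
y\doteqdot x_3-x_2,\quad z\doteqdot x_1-x_2,\quad s\doteqdot\tfrac1m\tr x,\quad
w\doteqdot e^s,\quad v\doteqdot w'=ws' .
\]
By \eqref{eq ODE},
\begin{equation}\label{eq y}
y''+\xi y'=2(m-1)e^{-2x_2}(e^{2y}-1).
\end{equation}
If $y\equiv0$, then
\begin{equation}\label{eq z}
z''+\xi z'=(m-1)e^{-2x_2}(e^{-2z}-1).
\end{equation}
If $y\equiv z\equiv0$, then
\begin{gather}
v'=\frac{v^2}{w}-\xi v+\frac{m-1}{w}-\frac w2,\label{eq v1}\\
v''+\Big(\xi-\frac{2v}{w}\Big)v'=(m-1)\frac{v(v^2-1)}{w^2}.\label{eq v2}
\end{gather}
The letter $C$ denotes positive constants depending only on $n$.

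\section{Splitting at infinity for capped shrinking GRS}\label{sec split}

The function $\zeta\doteqdot-\xi$ is strictly increasing in $t$. Where $\zeta>0$ we
define
\[
X\doteqdot x-\log(2\zeta)\one\quad\text{and}\quad Y\doteqdot L-\frac1{2\zeta}\one .
\]
Then \eqref{eq ODE} gives
\begin{equation}\label{eq XY}
\zeta'=|L|^2+\frac12,\qquad X'=Y-\frac{|L|^2}{\zeta}\one,\qquad
Y'=\zeta Y+r+\frac{|L|^2+\frac12}{2\zeta^2}\one .
\end{equation}
The following lemma is an analogue of splitting at infinity.

\begin{lemma}\label{lem split}
There is a constant $C_1=C_1(n)$ such that the following holds whenever $\rho$ is
sufficiently large, depending on $n$. Suppose that at some time a solution satisfies
\[
\zeta=\zeta_1\geq\rho,\qquad X=X^1\text{ with }|X^1|_\infty\leq\tfrac32,\qquad
|Y|\leq\tfrac{1}{100}\zeta_1 .
\]
Then it extends backward in $t$ until $\zeta=\rho$. On the interval where
$\rho\leq\zeta\leq\zeta_1$ we have
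\begin{equation}\label{eq split}
|X-X^1|_\infty\leq\frac18,\qquad |Y|\leq\frac{\zeta^2}{100\,\zeta_1}+\frac{C_1}{\zeta^3},
\qquad\int|L|^2\,dt\leq\frac{\zeta_1}4 .
\end{equation}
\end{lemma}

\begin{remark}
Let $F=2\sqrt f$. We have $f=\zeta^2-|L|^2-S+m$, $f'=\zeta+\tr L$ and
$f''=\zeta\tr Y+S+|L|^2+\frac12$. So on this interval
\[
\big|\,|\nabla F|-1\big|\leq C(\zeta^{-1}|Y|+\zeta^{-2})\quad\text{and}\quad
|\nabla^2F|\leq C(|Y|+\zeta^{-1}).
\]
Thus the bound for $Y$ yields the gradient and Hessian estimates of \cite{ChowLu}.
There they are deduced from a curvature bound. Here they are propagated inward from a
single level set, on which the curvature may be comparable to $f$.
\end{remark}

\begin{proof}[Proof of Lemma \ref{lem split}]
Let $\sigma$ be backward time, with $\sigma=0$ at the given time. We work on the
maximal interval on which $\zeta\geq\rho$, $|X|_\infty\leq2$ and $|Y|\leq\zeta/4$.
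There $|r|\leq C\zeta^{-2}$ and $|L|^2\leq2|Y|^2+\frac m2\zeta^{-2}$. Hence, for
$\rho$ large,
\begin{equation}\label{eq zeta}
\frac12\leq-\frac{d\zeta}{d\sigma}\leq\frac{\zeta^2}4 .
\end{equation}
By \eqref{eq XY}, for a suitable $C_1$ and for almost every $\sigma$,
\[
\frac{d|Y|}{d\sigma}\leq-\zeta|Y|+\frac{C}{\zeta^2}+\frac{\sqrt m\,|Y|^2}{\zeta^2}
\leq-\frac\zeta2|Y|+\frac{C_1}{2\zeta^2}.
\]
Let $h$ solve $\frac{dh}{d\sigma}=-\frac\zeta2h$ with $h(0)=\zeta_1/100$. Since
$\zeta^{-3}$ increases with $\sigma$, the function $h+C_1\zeta^{-3}$ is a
supersolution. Thus $|Y|\leq h+C_1\zeta^{-3}$. By \eqref{eq zeta},
\[
\frac{d}{d\sigma}\Big(\frac h\zeta\Big)\leq-\frac h4\quad\text{and}\quad
\frac{d}{d\sigma}\Big(\frac h{\zeta^2}\Big)\leq0 .
\]
The second inequality gives the bound for $Y$ in \eqref{eq split}, and in
particular $|Y|<\zeta/4$. The first gives $\int h\,d\sigma\leq\frac1{25}$.

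By \eqref{eq zeta} we also have $\int\zeta^{-3}d\sigma\leq\rho^{-2}$ and
$\int\zeta^{-2}d\sigma\leq2\rho^{-1}$. So $\int|Y|\,d\sigma\leq\frac1{20}$ for $\rho$
large. Since $|X'|_\infty\leq\frac32|Y|+\frac m2\zeta^{-3}$, we get
\[
|X-X^1|_\infty\leq\frac3{40}+\frac m{2\rho^2}\leq\frac18
\quad\text{and}\quad
\int|L|^2d\sigma\leq\frac{\zeta_1}{40}+\frac m\rho\leq\frac{\zeta_1}4 .
\]
All the variables stay bounded and the inequalities $|X|_\infty\leq2$ and
$|Y|\leq\zeta/4$ stay strict. So the interval ends only when $\zeta=\rho$.
\end{proof}

From now on we fix $\rho=\rho(n)$ so large that Lemma \ref{lem split} and Lemma
\ref{lem signs} below hold, and that the Ricci-flat cone has $|X|_\infty<\frac18$ when
$\zeta=\rho$. Let $\Sigma\doteqdot\{\zeta=\rho\}$, a hypersurface in the phase space
with coordinates $(x,L)$. We say that $P\in\Sigma$ is \textbf{conical} if the
solution through $P$ exists for all later $t$ and satisfies there
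\begin{equation}\label{eq conical}
|X|_\infty\leq2\quad\text{and}\quad|Y|\leq C_1\zeta^{-3}.
\end{equation}
Let $\mathcal{A}$ be the set of conical points. Using $\zeta$ as the independent
variable, we see that $\mathcal{A}$ is closed. It is bounded, and hence compact.

\begin{lemma}\label{lem signs}
If $\rho$ is large, then the following hold at every point of $\mathcal{A}$.
\begin{enumerate}
\item If $y'\neq0$, then $yy'<0$.
\item If $y=0$, then $y'=0$ and $|z'|\leq|z|$.
\item If $y=z=0$, then $y'=z'=0$, $v>0$ and $(v-1)v'\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq conical}, at all later times $|y|\leq4$, $|z|\leq4$ and
$0<L_i<\zeta^{-1}$. In particular $v$ is positive and bounded.

(1) Suppose that $y\geq0$ and $y'>0$. By \eqref{eq y} these inequalities persist and
$y''\geq0$, so $y$ is unbounded. This is a contradiction. The case $y\leq0$, $y'<0$ is
the same.

(2) By (1) we have $y'=0$, so $y\equiv0$. Then \eqref{eq z} reads $z''=\zeta z'-Vz$
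with $0<V\leq C\zeta^{-2}\leq1$. As long as $z'>|z|$, we have
$z''\geq(\zeta-1)z'\geq2z'$, and so both $z'-z$ and $z'+z$ increase. Hence this
inequality persists and $z$ is unbounded. The case $z'<-|z|$ is the same.

(3) By (2) we have $y\equiv z\equiv0$. If $v>1$ and $v'>0$, then by \eqref{eq v2} $v$
stays convex and increasing, and so it is unbounded. If $v<1$ and $v'<0$, then $v$
stays concave and decreasing until it vanishes. Both are impossible.
\end{proof}

We say that a solution is \textbf{$k$-capped} if at some time $T$ we have $b\to0$ and
$b'\to-k$, and $(g,f)$ extends smoothly over $\Sph^p\times\Sph^2$ at $t=T$. The Hopf
circles of $\Sph^3/\mathbb{Z}_k$ have length $2\pi b/k$, so $b'=-k$ is the condition
that there be no cone angle. The main result of this section says that $k$-capped
solutions approximate conical ones, with a cone which we may prescribe roughly.

\begin{theorem}\label{thm cap}
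For all large $k$ there is a continuous map $\mathcal{C}_k:[-1,1]^3\to\Sigma$ with the
following properties.
\begin{enumerate}
\item The solution through $\mathcal{C}_k(\hat X)$ is $k$-capped, with
$R=f\geq C^{-1}k$ at $t=T$. The region $\{\zeta\geq\rho\}$ has volume at least
$C^{-1}k^{(n-2)/2}$.
\item $|X(\mathcal{C}_k(\hat X))-\hat X|_\infty\leq\frac14$.
\item If $k_i\to\infty$, then every sequence $\mathcal{C}_{k_i}(\hat X^i)$
subconverges to a point of $\mathcal{A}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $\hat X$, define $\mu>0$ by $4\beta_0e^{\hat X_3}\mu^2=k$. Let $\sigma=T-t$.
Lemma \ref{lem IVP} provides a $k$-capped solution for small $\sigma>0$ with
\[
e^{x_1}=4\mu e^{\hat X_1},\qquad e^{x_2}=4\mu e^{\hat X_2},\qquad H=4\mu^2
\qquad\text{at }\sigma=0 .
\]
Rescale the metric by $\mu^2$ and let $\tilde\sigma=\mu\sigma$. The rescaled solution
has $\lambda=\frac12\mu^{-2}$ and $H_0=4$. Its parameters $\alpha_i$ in
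\eqref{eq cap data} are all $O(\mu^{-4})$. So by Lemma \ref{lem IVP}, as $k\to\infty$
it converges on $[0,3]$, uniformly in $\hat X$, to the solution with $\alpha=0$,
$\lambda=0$ and $H_0=4$. This solution is the cigar:
\[
u_1=u_2=0,\qquad \tilde\sigma e^{u_3}=\tanh\tilde\sigma,\qquad
|L|=\frac2{\sinh2\tilde\sigma},\qquad \zeta=2\coth2\tilde\sigma .
\]
Scaling back, at $\sigma=3/\mu$ we obtain
\begin{gather*}
\frac\zeta\mu\to2\coth6,\qquad\frac{|Y|}\zeta\to\frac1{\cosh6}<\frac1{200},\\
X-\hat X\to(\log\tanh6)\one+(0,0,\log\tanh3).
\end{gather*}
Hence, for $k$ large, $|X-\hat X|_\infty\leq\frac18$ there, and Lemma \ref{lem split}
applies with $\zeta_1\geq C^{-1}\sqrt k$. Let $\mathcal{C}_k(\hat X)$ be the point at
which $\zeta=\rho$. It depends continuously on $\hat X$ because $\zeta'>0$, and (2)
holds.

By \eqref{eq XY} and the last estimate in \eqref{eq split}, the $t$-interval on which
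$\zeta_1/2\leq\zeta\leq\zeta_1$ has length at least $\zeta_1/2$. On it the level sets
have volume at least $C^{-1}\zeta_1^m/k$. This gives the volume bound in (1). At $t=T$
we have $f'=0$, so that $R=f=4\mu^2$.

For (3), use $\zeta$ as the independent variable. By \eqref{eq split}, and since
$\zeta_1\to\infty$, the solutions subconverge on each compact subinterval of
$[\rho,\infty)$ to a solution satisfying \eqref{eq conical}. Along the limit $\zeta'$
is bounded, so the limit exists for all later $t$.
\end{proof}

\section{Shrinking GRS close to the Ricci-flat cone}\label{sec core}

By Lemma \ref{lem IVP}, given $\varepsilon>0$ and $R_0,y_0\in\mathbb{R}$, there is a
solution which extends smoothly over $\Sph^3/\mathbb{Z}_k$ at $t=0$, with
\[
c=0,\quad c'=1,\quad e^{x_2}=\varepsilon,\quad y=y_0,\quad R=f=R_0
\qquad\text{at }t=0 .
\]
We call it the \textbf{core} with parameters $(\varepsilon,R_0,y_0)$. If it reaches
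$\Sigma$, we denote the point at which it does so by $P(\varepsilon,R_0,y_0)$. The map
$P$ is defined on an open set and is continuous. By \eqref{eq y}, if $y_0=0$, then
$y\equiv0$. If $y_0\neq0$, then $y$ and $y'$ both have the sign of $y_0$ for all $t>0$.

\begin{theorem}\label{thm core}
There is a $t_1>0$ with the following property. Consider a sequence of cores with
$y_0=0$, $\varepsilon\to0$, $|R_0|\leq1$ and $R_0\to R_*$. Then eventually they exist
and satisfy $\xi>0$ on $(0,t_1]$, and the number of zeros of $z$ in $(0,t_1]$ tends to
infinity. A subsequence converges on compact subsets of $(0,t_1]$ to a solution with
$y\equiv z\equiv0$, $v\geq\frac12$ and
\begin{equation}\label{eq limit curv}
\lim_{t\to0}\frac{1-v^2}{w^2}=-\lim_{t\to0}\frac{v'}{w}=\frac{R_*}{nm}.
\end{equation}
If $R_*=0$, then the limit is the Ricci-flat cone.
\end{theorem}

\begin{proof}
Since $y\equiv0$, we have $x_1=s+\frac{3z}m$ and $x_2=x_3=s-\frac{pz}m$. Let
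\[
\gamma\doteqdot\frac{3p}m,\qquad U(z)\doteqdot pe^{-6z/m}+3e^{2pz/m}-m .
\]
The function $U$ is proper and strictly convex, with $U(0)=U'(0)=0$ and
$U''(0)=4\gamma$. Let a dot denote $w\frac d{dt}$, and set
\[
Z\doteqdot\dot z,\qquad E\doteqdot\gamma Z^2+(m-1)U(z),\qquad
\beta\doteqdot(m-1)v-wf' .
\]
For any $\lambda$, the definition of $H$ and \eqref{eq z} become
\begin{gather}
m(m-1)(v^2-1)=E+2mvwf'+w^2\big(H-2\lambda m-(f')^2\big),\label{eq constraint}\\
\dot Z=-\beta Z-\frac{m-1}{2\gamma}U'(z),\qquad\text{so that}\qquad
\dot E=-2\gamma\beta Z^2 .\label{eq osc}
\end{gather}

\emph{Step 1: the scale $\varepsilon$.} Rescale the metric by $\varepsilon^{-2}$. By
Lemma \ref{lem IVP}, the cores converge to the solution with $\lambda=0$ and $H_0=0$,
which is B\"ohm's Ricci-flat metric. For this solution \eqref{eq H} gives $H\equiv0$
and $f'\equiv0$. Since $v>0$ for small $t$, \eqref{eq constraint} gives
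$v=(1+\frac E{m(m-1)})^{1/2}$. So \eqref{eq osc} is an autonomous system in $(z,Z)$
with $\beta\geq m-1$. Its solution exists for all later times, and $E\to0$ by
LaSalle's principle. Hence $t\to\infty$, $v\to1$ and $w/t\to1$.

The quantities $E$, $v$ and $w/t$ are scale invariant. It follows that for every
$\delta>0$ there is an $A=A(\delta)$ such that the original cores eventually satisfy
\begin{equation}\label{eq start}
E<\delta,\qquad\tfrac12<v<2,\qquad\tfrac12<\tfrac wt<2,\qquad\xi>0
\qquad\text{at }t=A\varepsilon .
\end{equation}

\emph{Step 2: a uniform interval.} As long as $\xi>0$, the function $W$ is increasing,
and $W(0)=0$. So \eqref{eq H} gives $|f'(t)|\leq t\sup_{(0,t]}|\frac n2-f|$. If also
$t\leq1$, this implies $\sup|\frac n2-f|\leq n+2$, and so
\begin{equation}\label{eq f est}
|f'|\leq(n+2)t\quad\text{and}\quad|f-R_0|\leq(n+2)t^2 .
\end{equation}
Since $\xi$ is decreasing, this applies on $(0,A\varepsilon]$.

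Let $\delta\leq\delta_0$, where $\delta_0$ and $t_1$ are small constants depending only
on $n$. Consider the maximal interval in $[A\varepsilon,t_1]$, starting at
$A\varepsilon$, on which $\xi>0$ and $\frac12<v<2$. There $t/2\leq w\leq2t$, and
\eqref{eq f est} holds. Hence $\xi=mv/w-f'\geq1$ and $\beta>0$. By \eqref{eq osc} we
get $E\leq\delta$. By \eqref{eq constraint} we then get
\begin{equation}\label{eq v est}
|v^2-1|\leq\delta+Ct^2 .
\end{equation}
So the defining inequalities stay strict, all the variables stay bounded, and the
interval is all of $[A\varepsilon,t_1]$.

\emph{Step 3: oscillation.} The vector $(z,Z)$ never vanishes, since otherwise
$z\equiv0$, whereas $z\to-\infty$ as $t\to0$. By \eqref{eq osc}, it rotates clockwise
with angular velocity
\[
\frac{Z^2+\beta zZ+\frac{m-1}{2\gamma}zU'(z)}{z^2+Z^2}
\]
with respect to $dt/w$. The quadratic form $Z^2+(m-1)zZ+2(m-1)z^2$ is positive
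definite, because $m<9$. By \eqref{eq f est}, \eqref{eq v est} and $E\leq\delta_0$, the
angular velocity is therefore at least $C^{-1}$ on $[A\varepsilon,t_1]$, provided that
$\delta_0$ and $t_1$ are small. Since
$\int_{A\varepsilon}^{t_1}dt/w\geq\frac12\log\frac{t_1}{A\varepsilon}\to\infty$, the
number of zeros of $z$ tends to infinity.

\emph{Step 4: the limit.} By Step 2, a subsequence converges on compact subsets of
$(0,t_1]$. As $\delta$ is arbitrary, the limit has $z\equiv0$. It also satisfies
$\frac12\leq v\leq2$, $t/2\leq w\leq2t$, and \eqref{eq f est} with $R_*$ in place of
$R_0$. It is a warped product over an Einstein manifold with Einstein constant $m-1$.
Its radial and tangential Ricci eigenvalues are
\begin{equation}\label{eq NT}
N=\frac12-f''=-m\frac{v'}w\quad\text{and}\quad
Q=\frac12-f'\frac vw=-\frac{v'}w+(m-1)\frac{1-v^2}{w^2}.
\end{equation}
We have $R=N+mQ=f-(f')^2\to R_*$ as $t\to0$. The function $D\doteqdot Q-R/n$ is
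bounded, and $N=R/n-mD$. Differentiating, we find
\[
R'=2f'N\quad\text{and}\quad(w^nD)'=\Big(\frac1m-\frac2n\Big)w^nf'N .
\]
Since $w$ is increasing and $w^nD\to0$ as $t\to0$, it follows that
\[
|R(t)-R_*|+|D(t)|\leq C\int_0^t\bar t\,(|R|+|D|)(\bar t)\,d\bar t .
\]
Thus $N$ and $Q$ both tend to $R_*/n$, and \eqref{eq limit curv} follows from
\eqref{eq NT}. If $R_*=0$, then Gronwall's inequality gives $R\equiv D\equiv0$. In this
case $v\equiv1$, $w=t$ and $f'=t/2$ by \eqref{eq NT}.
\end{proof}

\begin{corollary}\label{cor core}
There are $\kappa\in(0,1)$ and $\varepsilon_0>0$ such that $P(\varepsilon,R_0,0)$ is
defined and has $|X|_\infty\leq\frac14$ whenever $\varepsilon\leq\varepsilon_0$ and
$|R_0|\leq\kappa$. Moreover, every sequence $P(\varepsilon_i,\pm\kappa,0)$ with
$\varepsilon_i\to0$ subconverges to a point at which
\[
y=y'=z=z'=0,\qquad v>0,\qquad\pm(v-1)<0,\qquad\pm v'<0 .
\]
\end{corollary}

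\begin{proof}
By Theorem \ref{thm core}, as $(\varepsilon,R_0)\to(0,0)$ the data of the core at $t_1$
converge to those of the Ricci-flat cone. So for $\varepsilon_0$ and $\kappa$ small,
these data lie in a compact set from which all solutions reach $\Sigma$, with
$v\geq\frac12$ along the way and with $|X|_\infty\leq\frac14$ at $\Sigma$.

Now consider a limit given by Theorem \ref{thm core} with $R_*=\pm\kappa$. By
\eqref{eq limit curv}, we have $\pm(v-1)<0$ and $\pm v'<0$ for small $t$. Equation
\eqref{eq v2} says that $(Ww^{-2}v')'=(m-1)Ww^{-4}v(v^2-1)$. Since $v>0$, both
inequalities persist up to $\Sigma$.
\end{proof}

\section{Compact shrinking GRS with large volume}\label{sec main}

Let $\mathcal{D}_k$ be the disk bundle over $\Sph^2$ with boundary
$\Sph^3/\mathbb{Z}_k$, and let $\mathcal{M}_k^n\doteqdot\partial(B^{p+1}\times\mathcal{D}_k)$.
This is the unit sphere bundle of the sum of a trivial bundle of rank $p+1$ and a
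complex line bundle of degree $k$ over $\Sph^2$. If $k$ is even, then this vector bundle
is trivial, and $\mathcal{M}_k$ is diffeomorphic to $\Sph^2\times\Sph^{n-2}$. By
matching a core with a cap, we obtain our main theorem.

\begin{theorem}\label{thm main}
Let $6\leq n\leq9$. For every sufficiently large integer $k$, there is a smooth
normalized shrinking GRS $(g_k,f_k)$ on $\mathcal{M}_k^n$ with
\[
\Vol(g_k)\geq C^{-1}k^{(n-2)/2},\qquad\diam(g_k)\geq C^{-1}k^{1/2},\qquad
\max R_{g_k}\geq C^{-1}k .
\]
In particular, for every $n\geq6$ there is a closed simply connected $n$-manifold which
carries normalized shrinking GRS of arbitrarily large volume.
\end{theorem}

\begin{proof}
We shall find $q=(\varepsilon,R_0,y_0)$ and $\hat X$ with $P(q)=\mathcal{C}_k(\hat X)$.
Let us call two points of $\Sigma$ \emph{aligned} if they have the same $x$. Two
aligned points coincide if and only if they have the same $s'$, $z'$ and $y'$.

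\emph{Step 1: the choice of $\varepsilon_1$.} We claim that there is an
$\varepsilon_1\leq\varepsilon_0$ such that, if $\varepsilon\leq\varepsilon_1$ and
$\tilde P\in\mathcal{A}$ is aligned with $P=P(\varepsilon,\pm\kappa,0)$, then
$\pm(s'(\tilde P)-s'(P))>0$.

Suppose that this fails for $+\kappa$. By Corollary \ref{cor core} and the compactness
of $\mathcal{A}$, we obtain aligned points $P$ and $\tilde P\in\mathcal{A}$ with
$y=z=0$, $v(\tilde P)\leq v(P)<1$ and $v'(P)<0$. At both points $y'=z'=0$ and $v>0$.
Since $\xi=-\rho<0$, the right side of \eqref{eq v1} is increasing in $v>0$. So
$v'(\tilde P)\leq v'(P)<0$, which contradicts Lemma \ref{lem signs}(3). For $-\kappa$,
reverse the inequalities.

\emph{Step 2: the choice of $\varepsilon_2$.} Along a core with $y_0=0$, write
\[
(z,z')=\varrho\,(\cos\theta,-\sin\theta),\qquad\varrho>0,
\]
where $\theta$ is continuous and lies in $(\frac\pi2,\frac{3\pi}2)$ for small $t$. At
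each zero of $z$ we have $\theta'=1$. So $\theta$ is at least $\pi$ times the number of
preceding zeros. From now on $\theta$ denotes the value at $\Sigma$. It is a continuous
function of $(\varepsilon,R_0)$. By Theorem \ref{thm core}, it tends to infinity as
$\varepsilon\to0$, uniformly for $|R_0|\leq\kappa$. Choose first an even integer $j$ and
then $\varepsilon_2<\varepsilon_1$ so that $\phi\doteqdot\theta-j\pi$ satisfies
\begin{equation}\label{eq phi}
\phi<-\tfrac\pi2\ \text{ if }\varepsilon=\varepsilon_1,\qquad
\phi>\tfrac\pi2\ \text{ if }\varepsilon=\varepsilon_2 .
\end{equation}
Suppose that $\pm\phi\in[\frac\pi3,\frac\pi2]$ and that $\tilde P\in\mathcal{A}$ is
aligned with $P$. Lemma \ref{lem signs}(2) gives
$|z'(\tilde P)|\leq\varrho\cos\phi<\varrho|\sin\phi|$. Hence
$\pm(z'(\tilde P)-z'(P))>0$.

\emph{Step 3: the choice of $\eta$ and $k$.} Let
$\mathcal{Q}\doteqdot[\varepsilon_2,\varepsilon_1]\times[-\kappa,\kappa]\times[-\eta,\eta]$.
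If $\eta>0$ is small, then $P$ is defined on $\mathcal{Q}$, with
$|X(P)|_\infty\leq\frac12$ and $(z,z')\neq0$. So $\phi$ extends continuously to
$\mathcal{Q}$, and \eqref{eq phi} still holds. After decreasing $\eta$, for all
$q\in\mathcal{Q}$ and all $\tilde P\in\mathcal{A}$ aligned with $P=P(q)$ we have
\begin{equation}\label{eq faces}
\begin{aligned}
\pm\big(s'(\tilde P)-s'(P)\big)&>0&&\text{if }R_0=\pm\kappa,\\
\pm\big(z'(\tilde P)-z'(P)\big)&>0&&\text{if }\pm\phi\in[\tfrac\pi3,\tfrac\pi2],\\
\pm\big(y'(P)-y'(\tilde P)\big)&>0&&\text{if }y_0=\pm\eta .
\end{aligned}
\end{equation}
Indeed, the first two lines are strict inequalities imposed on closed sets, and they
hold for $y_0=0$ by Steps 1 and 2. So they hold for small $\eta$ by the compactness of
$\mathcal{A}$. For the third line, $\pm y>0$ and $\pm y'>0$ at $P$, while
$\pm y'\leq0$ at $\tilde P$ by Lemma \ref{lem signs}(1).

Now fix $\eta$. By Theorem \ref{thm cap}(3) and the same compactness argument, for all
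large $k$ the inequalities \eqref{eq faces} also hold for every $\tilde P$ in the image
of $\mathcal{C}_k$ which is aligned with $P(q)$.

\emph{Step 4: matching.} Let $\chi:\mathbb{R}\to[-1,1]$ be continuous, odd and
nondecreasing, with $\chi=0$ on $[0,\frac\pi3]$ and $\chi=1$ on $[\frac\pi2,\infty)$.
For $(\hat X,q)$ in the box $[-1,1]^3\times\mathcal{Q}$, let
$\tilde P=\mathcal{C}_k(\hat X)$ and $P=P(q)$, and define
\begin{align*}
G_0&\doteqdot X(\tilde P)-X(P)\in\mathbb{R}^3,\\
G_1&\doteqdot\chi(\phi)+(1-|\chi(\phi)|)\big(z'(\tilde P)-z'(P)\big),\\
G_2&\doteqdot s'(\tilde P)-s'(P)+K\frac{R_0}\kappa|G_0|,\\
G_3&\doteqdot y'(P)-y'(\tilde P)+K\frac{y_0}\eta|G_0| .
\end{align*}
By Theorem \ref{thm cap}(2), the $i$th component of $G_0$ has the sign $\pm$ on the face
$\hat X_i=\pm1$. By \eqref{eq phi}, $G_1=-1$ on the face $\varepsilon=\varepsilon_1$ and
$G_1=1$ on the face $\varepsilon=\varepsilon_2$. By \eqref{eq faces}, $\pm G_2>0$ on the
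part of the face $R_0=\pm\kappa$ where $G_0=0$. By compactness, this holds on the whole
face if the constant $K$ is large. In the same way $\pm G_3>0$ on the face
$y_0=\pm\eta$.

The Poincar\'e--Miranda theorem (\cite{Miranda}) says that a continuous map from a box
in $\mathbb{R}^6$ to $\mathbb{R}^6$ has a zero if each component takes opposite signs on
the corresponding pair of opposite faces. So the $G_i$ have a common zero. There $P$ and
$\tilde P$ are aligned and have the same $s'$ and $y'$. If $\chi(\phi)\neq0$, then $G_1$
would have the sign of $\chi(\phi)$, by the second line of \eqref{eq faces}. Hence
$\chi(\phi)=0$ and $z'(P)=z'(\tilde P)$. We conclude that $P=\tilde P$.

\emph{Step 5: conclusion.} The core with parameters $q$ is thus $k$-capped. So it
defines a smooth normalized shrinking GRS on
\[
\big(B^{p+1}\times(\Sph^3/\mathbb{Z}_k)\big)\cup\big(\Sph^p\times\mathcal{D}_k\big)
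=\mathcal{M}_k .
\]
The bounds for the volume and the scalar curvature are Theorem \ref{thm cap}(1). The
$1$-Lipschitz function $2\sqrt f$ is at most $2$ at $t=0$ and at least $C^{-1}\sqrt k$
at $t=T$, which gives the bound for the diameter.

For the last assertion, take $k$ even if $n\leq9$. If $n\geq10$, take the product of the
examples on $\Sph^2\times\Sph^4$ with the round $\Sph^{n-6}$ satisfying $\Rc=\frac12g$,
and add the constant $\frac{n-6}2$ to the potential.
\end{proof}

\begin{remark}
For large $k$ the metrics $g_k$ are not Einstein, by Bishop's theorem. They are not
K\"ahler, since the square of every class in $H^2(\mathcal{M}_k;\mathbb{R})$ vanishes. A
compact soliton which is nowhere locally K\"ahler, non-Einstein and locally irreducible
was recently found by Buttsworth and Wood (\cite{BW}), with a computer-assisted proof.
\end{remark}

\begin{remark}
As $k\to\infty$, the parameters $q$ subconverge in $\mathcal{Q}$, and the limit has
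$P(q)\in\mathcal{A}$. So the $k$-fold covers of larger and larger regions of
$\mathcal{M}_k$ subconverge smoothly to a complete noncompact shrinking GRS on
$\mathbb{R}^{p+1}\times\Sph^3$. The $\mathcal{M}_k$ themselves collapse, since the Hopf
circles at $t=0$ have length $O(k^{-1})$. This is consistent with the injectivity radius
estimate of \cite{MW}. Our method does not decide whether the volume is bounded in terms
of the entropy, and it says nothing about dimensions $4$ and $5$.
\end{remark}

\textbf{Example}. Large volume is a stronger property than large diameter. Consider the
normalized shrinking GRS on the $2$-sphere with one orbifold point of order $k$
(\cite{LFWu}). The values $R_-<1<R_+$ of $R$ at the two poles satisfy
$R_+e^{-R_+}=R_-e^{-R_-}$ and $R_+-1=k(1-R_-)$. So $R_+\to\infty$, and the diameter tends
to infinity with $k$. However, the area equals $\int R=4\pi(1+k^{-1})\leq8\pi$.

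\section{Standard initial value problems}

The existence of solutions near a singular orbit is known; see Buzano (\cite{Buzano}).
We need continuous dependence on the data, up to degenerate values of the parameters, and
so we include a proof.

For a core, let $j=1$, and write $c=te^{u_1}$, $a=a_0e^{u_2}$ and $b=b_0e^{u_3}$. Then
\[
r_1=(p-1)t^{-2}e^{-2u_1},\qquad r_3=\alpha_3e^{2u_3-4u_2},\qquad
r_2=\alpha_2e^{-2u_2}-r_3,
\]
where $\alpha_2=4a_0^{-2}$ and $\alpha_3=2b_0^2a_0^{-4}$. For a cap, let $j=3$, let $t$
denote the distance to the singular orbit, and write $c=c_0e^{u_1}$, $a=a_0e^{u_2}$ and
$b=kte^{u_3}$. Then
\begin{equation}\label{eq cap data}
\begin{gathered}
r_1=\alpha_1e^{-2u_1},\qquad r_3=\alpha_3t^2e^{2u_3-4u_2},\qquad
r_2=\alpha_2e^{-2u_2}-r_3,\\
\alpha_1=(p-1)c_0^{-2},\qquad\alpha_2=4a_0^{-2},\qquad\alpha_3=2k^2a_0^{-4}.
\end{gathered}
\end{equation}
In either case \eqref{eq ODE} becomes a system for $(u,L,\xi)$, with
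$u_i'=L_i-\delta_{ij}/t$, which makes sense for all real $\alpha_i$. Let $d=d_j$.

\begin{lemma}\label{lem IVP}
For all real $\alpha_i$, $\lambda$ and $H_0$, this system has a unique solution of the
form
\[
u_i=t^2\omega_i,\qquad L_i=\frac{\delta_{ij}}t+t\Lambda_i,\qquad\xi=\frac dt+t\,\Xi,
\]
where $\mathbf{u}=(\omega,\Lambda,\Xi)$ is an analytic function of $t^2$ near $0$, and
$H\to H_0$ as $t\to0$. On compact subintervals of its maximal interval $[0,t_{\max})$,
the function $\mathbf{u}$ depends continuously on $(\alpha,\lambda,H_0)$. When the
$\alpha_i$ come from a metric as above, $(g,f)$ is smooth across the singular orbit, and
$R=H_0$ there.
\end{lemma}

\begin{proof}
Substitution gives $t\mathbf{u}'=M\mathbf{u}+B+t^2\Phi(t^2,\mathbf{u},\alpha)$. Here
$\Phi$ is entire, $B$ is linear in $(\alpha,\lambda)$, and $M$ is a constant block
diagonal matrix. For $i\neq j$, the block acting on $(\omega_i,\Lambda_i)$ has the
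eigenvalues $-2$ and $-d-1$. The block acting on $(\omega_j,\Lambda_j,\Xi)$ is
\[
\begin{pmatrix}-2&1&0\\2-2d&-d-1&-1\\0&-2d&-1\end{pmatrix}.
\]
It has the eigenvalues $0$, $-3$ and $-d-1$, and its kernel is spanned by $(1,2,-4d)$.
The corresponding part of $B$ is $(0,-\lambda,-\lambda)$. It lies in the range, being
orthogonal to the left null vector $(1-d,1,-1)$. So the solutions of
$M\mathbf{u}_0+B=0$ form a line. We have
\[
H(0)=2d\,\Xi-2d\Lambda_j+2d(d-1)\omega_j-\sum_{i\neq j}d_ir_i(0)+2\lambda m,
\]
which changes by $-6d(d+1)\neq0$ along $(1,2,-4d)$. Hence $H_0$ determines
$\mathbf{u}_0$, continuously in the parameters.

Regarding $\mathbf{u}$ as a function of $\tau=t^2$, the equation is equivalent to
\[
\mathbf{u}(\tau)=\mathbf{u}_0+\frac\tau2\int_0^1\nu^{-M/2}\,
\Phi\big(\nu\tau,\mathbf{u}(\nu\tau),\alpha\big)\,d\nu .
\]
The matrices $\nu^{-M/2}$ are bounded for $\nu\in(0,1]$. So the right side is a
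contraction on a ball of bounded holomorphic functions on a small disk
$|\tau|<\tau_0$, locally uniformly in the parameters. This gives existence, uniqueness
and continuous dependence near $t=0$. For larger $t$ the system is regular.

Finally, the $u_i$ are even in $t$ and vanish at $0$, and $f'=\tr L-\xi$ is odd and
analytic. These are the usual conditions for smoothness of $(g,f)$ at the singular orbit.
There $R=H_0$ by \eqref{eq H}.
\end{proof}

\end{document}
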